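\documentclass[11pt,reqno,centertags]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Uniqueness of ground states]{Uniqueness of ground states of semilinear equations involving operators of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\bf Abstract.} We consider the ground states of the problem
$$
A(D)u+\lambda u=u^p\quad{\rm in}\quad \R^N,
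$$
where $N\ge1$, $\lambda>0$, $p\ge2$ is a subcritical integer, and $A(D)$ is either $(-\Delta)^s$ with an arbitrary $s>0$ or, more generally, an operator with symbol
$$
A(\xi)=\norm{\xi}_0^{2s_0}+\dots+\norm{\xi}_k^{2s_k}.
$$
Here $s_j>0$, $\norm{\cdot}_0$ is a norm with a mild curvature property and the other $\norm{\cdot}_j$ are seminorms. We prove that the ground state is unique up to symmetries and nondegenerate, without a maximum principle or radial symmetry. It follows that the optimizer of the Gagliardo--Nirenberg inequality for the embedding of $H^s(\R^N)$ into $L^q(\R^N)$ is unique up to symmetries for every order, every dimension and every even subcritical $q$. The proof expresses the best constant through integrals over random regular graphs and applies the logarithmic Brunn--Minkowski inequality to these integrals.
\end{quote}

\section{Introduction}

This paper is concerned with the uniqueness and the nondegeneracy of the ground states of the problem
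$$
A(D)u+\lambda u=u^p\quad{\rm in}\quad\R^N, \leqno{(P_\lambda)}
$$
where $N\ge1$, $\lambda>0$, $p\ge2$ is an integer and $A(D)$ is the Fourier multiplier with symbol $A(\xi)\ge0$. The solutions of $(P_\lambda)$ are the profiles of solitary waves for equations of Schr\"odinger and Korteweg--de Vries type. The model case is
\begin{equation}\label{1.1}
(-\Delta)^su+u=u^p\quad{\rm in}\quad\R^N,\qquad s>0,\quad (N-2s)p<N+2s.
\end{equation}
For odd $p$, the ground states of \eqref{1.1} are, up to scaling, the optimizers of the Gagliardo--Nirenberg inequality
\begin{equation}\label{1.2}
\norm{u}_{L^q}\le C\norm{(-\Delta)^{s/2}u}_{L^2}^{\vartheta}\norm{u}_{L^2}^{1-\vartheta},\qquad q=p+1,\quad \vartheta=\frac{N(q-2)}{2sq}.
\end{equation}

In the case $s=1$, uniqueness is a theorem of Kwong \cite{K}, and nondegeneracy goes back to \cite{W,K}. For $0<s<1$, both properties were established by Frank and Lenzmann \cite{FL} on the line and by Frank, Lenzmann and Silvestre \cite{FLS} in all dimensions. These works hold for all real subcritical $p>1$. They use that the ground state is positive and radial, and they count the sign changes of radial solutions of the linearized equation.

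In the case $s>1$ the maximum principle is lost. For instance, the ground states of \eqref{1.1} with $s=2$ change sign. Most of the literature deals with
\begin{equation}\label{1.3}
\Delta^2u-\beta\Delta u+\lambda u=u^p\quad{\rm in}\quad\R^N,
\end{equation}
see \cite{FIP,BCSN}. If $\beta\ge2\sqrt\lambda$, the operator is a product of two second order operators and the maximum principle is recovered. In this regime, uniqueness was proved by Amick and Toland \cite{AT} for $N=1$, $p=2$, and positive solutions in $\R^N$ are treated in the recent preprint \cite{MD}. Small higher order perturbations of the case $s=1$ were handled in \cite{BCSN,CHS}. On the other hand, for $\beta<0$ the ground states of the fourth order Schr\"odinger equation may be nonradial, and hence not unique up to translations \cite{LW}.

For operators of arbitrary order, Lenzmann and Sok \cite{LS} showed by rearrangement in Fourier space that the optimizers of \eqref{1.2} are radial and real valued, up to translations and phase, whenever $q$ is an even integer. They pointed out that the known proofs of uniqueness do not extend to $s>1$, and left the uniqueness of the optimizers open, see the remarks after \cite[Theorem 2]{LS}. We settle this problem for all $N$, $s$ and $q$ covered by their theorem, and also for a large class of anisotropic operators.

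\medskip

Our standing hypotheses are the following. The symbol has the form
\begin{equation}\label{a}
A(\xi)=\sum_{j=0}^k\norm{\xi}_j^{2s_j},
\end{equation}
where $k\ge0$, $s_j>0$, $\norm{\cdot}_0$ is a norm and $\norm{\cdot}_1,\dots,\norm{\cdot}_k$ are seminorms on $\R^N$. Let $\cO$ be the largest open subset of $\R^N\setminus\{0\}$ on which $\norm{\cdot}_0^2$ is of class $C^2$ with positive definite Hessian. It is a cone and $\cO=-\cO$. We assume that
\begin{equation}\label{b}
\cO\ \text{ is dense in }\ \R^N,
\end{equation}
and that the integer $p\ge2$ is subcritical in the sense that
\begin{equation}\label{p}
\int_{\R^N}(1+A(\xi))^{-\frac{p+1}{p-1}}\,d\xi<+\infty.
\end{equation}

Conditions \eqref{a} and \eqref{b} hold for $(-\Delta)^s$, for every finite sum of such operators with positive coefficients, and for $\sum_i|D_i|^{2s}$ with $s>\frac12$. They also hold if $A$ is a convex homogeneous polynomial which is positive outside the origin. Indeed, $\norm{\cdot}_0^2$ is then real analytic in $\R^N\setminus\{0\}$, and its Hessian is positive definite at the points of the unit ball farthest from the origin. For $A(\xi)=|\xi|^{2s}$, condition \eqref{p} is the one in \eqref{1.1}.

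We write $q=p+1$ and $m=\lambda+A$, and we denote by $\hat u=\cF u$ the unitary Fourier transform. Let $H$ be the Hilbert space of the real valued $u\in L^2(\R^N)$ with
$$
\norm{u}_m^2:=\int_{\R^N}m|\hat u|^2\,d\xi<+\infty.
$$
By \eqref{p}, $H$ is embedded in $L^q(\R^N)$. A {\it weak solution} of $(P_\lambda)$ is a critical point in $H$ of the action
$$
J_\lambda(u)=\frac12\norm{u}_m^2-\frac1q\int_{\R^N}u^q\,dx,
$$
and a {\it ground state} is a nontrivial weak solution of least action.

Our first theorem gives the uniqueness.

\begin{theorem}\label{teo 1}
Assume that \eqref{a}, \eqref{b} and \eqref{p} hold, and let $\lambda>0$. Then,

$(i)$ problem $(P_\lambda)$ has exactly one ground state $Q$ with $\hat Q>0$. The ground states are the functions $Q(\cdot-x_0)$ if $p$ is even, and $\pm Q(\cdot-x_0)$ if $p$ is odd, where $x_0\in\R^N$.

$(ii)$ $Q$ is invariant under every orthogonal map which preserves $A$.

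$(iii)$ if $p$ is odd, the complex valued minimizers of $\norm{u}_m/\norm{u}_{L^q}$ are the functions $\alpha Q(\cdot-x_0)$ with $\alpha\in\C\setminus\{0\}$ and $x_0\in\R^N$.
\end{theorem}

Next, we consider the linearized operator $L=A(D)+\lambda-pQ^{p-1}$, which maps $H$ into its dual. The description of its kernel is the usual spectral hypothesis in the study of stability and blow-up of solitary waves.

\begin{theorem}\label{teo 2}
Under the hypotheses of Theorem \ref{teo 1}, the ground state is nondegenerate, that is,
$$
\ker L={\rm span}\{\partial_1Q,\dots,\partial_NQ\}.
$$
\end{theorem}

Both theorems come from a convexity property of the best constant
\begin{equation}\label{S}
S(m)=\inf\Big\{\norm{u}_m^2:\ u\in H,\ \int_{\R^N}u^q\,dx=1\Big\}
\end{equation}
as a function of the symbol. Since $S$ is an infimum of linear functions of $m$, it is concave, and two ground states with different $|\hat u|$ would produce a corner in its graph. We exclude corners by an inequality in the opposite direction,
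\begin{equation}\label{1.8}
S(m)^2\le S(m^+)S(m^-),\qquad m^\pm=m\pm\varepsilon\varphi+O(\varepsilon^2)m,
\end{equation}
where $\varphi$ is any even test function in $\cO$. To prove \eqref{1.8}, we recover $S(m)$ from the growth rate of integrals attached to large random $q$-regular graphs, in which each edge carries a frequency with weight $1/m$. For each graph, the analogue of \eqref{1.8} follows from the logarithmic Brunn--Minkowski inequality. That inequality was conjectured in \cite{BLYZ}, and was proved for complex bodies in \cite{R} and for all symmetric bodies in the recent preprint \cite{O}. It is the only deep result that we quote.

Some ingredients of this argument have precedents. Brascamp and Lieb \cite{BL} passed from the log-concavity of traces to the convexity of a lowest eigenvalue, which corresponds to $q=2$. Galanis, \v Stefankovi\v c and Vigoda \cite{GSV} computed second moments on random regular graphs through the multiplicativity of norms. Saroglou \cite{Sa} transferred the logarithmic Brunn--Minkowski inequality from the volume to other measures. Positivity properties of $\hat Q$ were used by Albert \cite{A} to study $L$ in dimension one.

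By scaling, Theorem \ref{teo 1} answers the question of \cite{LS}.

\begin{theorem}\label{teo 3}
Let $N\ge1$, $s>0$, and let $q\ge4$ be an even integer with $(N-2s)q<2N$. Let $Q$ be the ground state of \eqref{1.1} with $p=q-1$ given by Theorem \ref{teo 1}. Then the optimizers of \eqref{1.2} in $H^s(\R^N;\C)$ are exactly the functions
$$
\alpha\,Q(\mu(x-x_0)),\qquad \alpha\in\C\setminus\{0\},\quad\mu>0,\quad x_0\in\R^N.
$$
\end{theorem}

Our last result deals with the problem with prescribed mass $M>0$,
\begin{equation}\label{I}
I(M)=\inf\Big\{\frac12\int_{\R^N}A|\hat u|^2\,d\xi-\frac1q\int_{\R^N}u^q\,dx:\ u\in H,\ \norm{u}_{L^2}^2=M\Big\}.
\end{equation}
When $A$ is not homogeneous, two minimizers could a priori have different Lagrange multipliers. The same convexity property rules this out.

\begin{theorem}\label{teo 4}
Assume that \eqref{a}, \eqref{b} and \eqref{p} hold and that $-\infty<I(M)<0$. Then \eqref{I} has at most one minimizer, up to translations and, if $p$ is odd, up to sign.
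\end{theorem}

In particular, Theorems \ref{teo 1}, \ref{teo 2} and \ref{teo 4} apply to \eqref{1.3} for all $\beta\ge0$. We stress that the method needs $p$ to be an integer, and that it gives no information on solutions other than ground states.

The remaining sections are arranged in this way. Section 2 gives the existence of ground states and reduces them to functions with positive Fourier transform. In Section 3 we prove the convexity property of $S(m)$, and in Section 4 we deduce the four theorems from it. The facts on multilinear forms and random graphs are proved in the Appendix.

\section{Ground states}

In this section, we show that ground states exist and that they are determined, up to symmetries, by the modulus of their Fourier transform.

Let $w=m^{-1/2}$, $q'=\frac q{q-1}$ and $r=\frac{2q}{q-2}$. Condition \eqref{p} says that $w\in L^r(\R^N)$, and $\frac1{q'}=\frac12+\frac1r$. Hence $\norm{wf}_{L^{q'}}\le\norm{w}_{L^r}\norm{f}_{L^2}$, and the embedding $H\subset L^q(\R^N)$ follows from the Hausdorff--Young inequality. By Young's inequality, the convolution of $q$ functions in $L^{q'}$ is continuous and
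\begin{equation}\label{2.1}
\norm{g_1*\dots*g_q}_{L^\infty}\le\prod_{i=1}^q\norm{g_i}_{L^{q'}}.
\end{equation}
With $c_0=(2\pi)^{-N(p-1)/2}$, we have for $u_i\in H$ that
\begin{equation}\label{2.2}
\begin{split}
\int_{\R^N}u_1\cdots u_q\,dx&=c_0\,(\hat u_1*\dots*\hat u_q)(0),\\
\cF(u_1\cdots u_p)&=c_0\,\hat u_1*\dots*\hat u_p.
\end{split}
\end{equation}
Since $H\subset L^p(\R^N)$, the product $u_1\cdots u_p$ is integrable. Therefore, weak solutions of $(P_\lambda)$ and elements of $\ker L$ have continuous Fourier transforms.

For $u\in H$ the function $|\hat u|$ is even. So \eqref{2.2} gives
\begin{equation}\label{2.3}
S(m)^{-q/2}=c_0\Lambda(m),
\end{equation}
where
$$
\Lambda(m)=\sup\big\{(wf)^{*q}(0):\ f\ge0\ \text{even},\ \norm{f}_{L^2}=1\big\}
$$
and $g^{*q}$ is the convolution of $q$ copies of $g$. We define $S$ and $\Lambda$ in the same way for every even continuous symbol which is comparable to $m$, that is, which lies between two positive multiples of $m$. Identity \eqref{2.3} remains true for such symbols.

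\begin{lemma}\label{lm 2.1}
The infimum \eqref{S} is attained. The ground states of $(P_\lambda)$ are the functions $S(m)^{\frac1{q-2}}u$, where $u$ is a minimizer, and their action is
\begin{equation}\label{d}
d(\lambda)=\Big(\frac12-\frac1q\Big)S(\lambda+A)^{\frac q{q-2}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\norm{u_n}_m=1$ and $\int u_n^q\,dx\to S(m)^{-q/2}$, and put $u_n^R=\cF^{-1}(\chi_{B_R}\hat u_n)$. We have
$$
\norm{u_n-u_n^R}_{L^q}\le\norm{w}_{L^r(\R^N\setminus B_R)}\quad{\rm and}\quad \norm{u_n^R}_{L^q}^q\le\lambda^{-1}\norm{u_n^R}_{L^\infty}^{q-2}.
$$
We fix $R$ large. After translations, $|u_n^R(0)|$ is then bounded away from zero. Along a subsequence, $u_n\rightharpoonup u\ne0$ in $H$, and $u_n\to u$ a.e.\ because $H\subset H^{s_0}(\R^N)$. The Brezis--Lieb lemma \cite[Theorem 2]{BrL} yields
$$
\int_{\R^N}u_n^q\,dx=\int_{\R^N}u^q\,dx+\int_{\R^N}(u_n-u)^q\,dx+o(1).
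$$
For $t=\norm{u}_m^2\in(0,1]$, this implies $1\le t^{q/2}+(1-t)^{q/2}$. Hence $t=1$, the convergence is strong, and $S(m)$ is attained.

A nontrivial weak solution $v$ satisfies $\norm{v}_m^2=\int v^q\,dx$. Thus $J_\lambda(v)=(\frac12-\frac1q)\norm{v}_m^2\ge d(\lambda)$, with equality if and only if a positive multiple of $v$ minimizes \eqref{S}. Conversely, if $u$ is a minimizer, its Euler--Lagrange equation shows that $S(m)^{\frac1{q-2}}u$ is a weak solution.
\end{proof}

The next lemma follows the phase retrieval argument of \cite{LS}.

\begin{lemma}\label{lm 2.2}
Let $u$ be a ground state, $g=|\hat u|$ and $Q=\cF^{-1}g$. Then $Q$ is a ground state, $g>0$ in $\R^N$, and $u=\sigma Q(\cdot-x_0)$ for some $x_0\in\R^N$ and some $\sigma\in\{-1,1\}$ with $\sigma^q=1$.
\end{lemma}

\begin{proof}
We have $\norm{Q}_m=\norm{u}_m$, and $\int Q^q\,dx\ge\int u^q\,dx$ by \eqref{2.2}. By Lemma \ref{lm 2.1}, equality holds and $Q$ is a ground state. In particular,
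\begin{equation}\label{2.5}
mg=c_0\,g^{*p}\quad{\rm in}\quad\R^N.
\end{equation}
The set $U=\{g>0\}$ is open, symmetric and nonempty, so $U+U$ contains a ball $B_\rho$ centered at the origin. By \eqref{2.5}, $U$ is the sum of $p$ copies of $U$. If $p$ is odd, we get $U\supset U+U+U\supset U+B_\rho$. If $p$ is even, we get $U\supset U+U\supset B_\rho$, and again $U\supset U+B_\rho$. Hence $U=\R^N$.

Now $\zeta=\hat u/g$ is continuous, $|\zeta|=1$ and $\zeta(-\xi)=\overline{\zeta(\xi)}$. The equality $\int Q^q\,dx=\int u^q\,dx$ forces
$$
\zeta(\xi_1)\cdots\zeta(\xi_q)=1\quad\text{whenever}\quad\xi_1+\dots+\xi_q=0.
$$
Thus $\sigma=\zeta(0)$ is real and $\sigma^q=1$. Choosing the points $\xi,\eta,-\xi-\eta,0,\dots,0$, we see that $\zeta/\sigma$ is a continuous character of $\R^N$. So $\zeta(\xi)=\sigma e^{-ix_0\cdot\xi}$ for some $x_0$.
\end{proof}

\section{Convexity of the best constant}

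In this section, we establish the inequality behind \eqref{1.8}. We split the symbol as $m=m_0+\dots+m_k$, where
$$
m_0(\xi)=\lambda+\norm{\xi}_0^{2s_0}\quad{\rm and}\quad m_j(\xi)=\norm{\xi}_j^{2s_j}\quad{\rm for}\ \ j\ge1,
$$
and we denote the dual unit balls by
$$
\Theta_j=\{\theta\in\R^N:\ |\theta\cdot\xi|\le\norm{\xi}_j\ \ \text{for all }\xi\in\R^N\}.
$$

\begin{proposition}\label{pr 3.1}
Let $m_0^+$ and $m_0^-$ be even continuous functions, comparable to $m_0$, such that
\begin{equation}\label{3.1}
\big(\lambda+|\theta\cdot\xi|^{s_0}|\theta\cdot\eta|^{s_0}\big)^2\le m_0^+(\xi)\,m_0^-(\eta),\qquad\forall\,\xi,\eta\in\R^N,\ \ \theta\in\Theta_0.
\end{equation}
Then the symbols $m^\pm=m_0^\pm+m_1+\dots+m_k$ satisfy
$$
S(m)^2\le S(m^+)S(m^-).
$$
\end{proposition}

We use two inequalities from convex geometry. The first one is the Pr\'ekopa--Leindler inequality, see \cite{BL}: if $F,F^+,F^-\ge0$ are measurable in $\R^D$ and $F(\frac{x+y}2)^2\ge F^+(x)F^-(y)$ for all $x,y$, then $(\int F)^2\ge\int F^+\int F^-$.

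The second one is the logarithmic Brunn--Minkowski inequality \cite[Theorem 1.1]{O}. Let $K^\pm\subset\R^D$ be compact convex sets with nonempty interior and $K^\pm=-K^\pm$, and let $h_{K^\pm}(y)=\max_{x\in K^\pm}x\cdot y$. Then the set
\begin{equation}\label{3.2}
W=\Big\{x\in\R^D:\ x\cdot y\le\sqrt{h_{K^+}(y)h_{K^-}(y)}\ \ \text{for all }y\in\R^D\Big\}
\end{equation}
has Lebesgue measure
\begin{equation}\label{3.3}
|W|\ge\sqrt{|K^+|\,|K^-|}.
\end{equation}

Next, we introduce the graph integrals. By a {\it kernel} we mean a bounded, nonnegative, compactly supported function $T$ on $(\R^D)^q$ which is continuous almost everywhere and symmetric in its $q$ arguments. Its norm is
$$
\norm{T}=\sup\Big\{\int T(\xi_1,\dots,\xi_q)f(\xi_1)\cdots f(\xi_q)\,d\xi:\ f\ge0,\ \norm{f}_{L^2(\R^D)}=1\Big\}.
$$
For $n\ge1$ and $x=(x_1,\dots,x_{qn})\in(\R^D)^{qn}$, let
$$
T^{\otimes n}(x)=\prod_{i=0}^{n-1}T(x_{iq+1},\dots,x_{iq+q}).
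$$
For a permutation $\pi$ of $\{1,\dots,qn\}$, we put
$$
Z_\pi(T)=\int T^{\otimes n}(x_1,\dots,x_{qn})\,T^{\otimes n}(x_{\pi(1)},\dots,x_{\pi(qn)})\,dx.
$$
One may view $\pi$ as a $q$-regular bipartite graph, with a variable $x_e$ on each edge and a factor $T$ at each vertex. We denote by $\E$ the average over all $\pi$. In Proposition \ref{pr 5.1} we prove that
\begin{equation}\label{3.4}
\norm{T}=\lim_{n\to\infty}\big(\E Z_\pi(T)\big)^{\frac1{2n}}.
\end{equation}

For $\delta>0$, we consider on $(\R^N)^q$ the kernel
$$
T_\delta(\xi_1,\dots,\xi_q)=\chi_{\{|\xi_1+\dots+\xi_q|\le\delta\}}\prod_{i=1}^q\chi_{\{|\xi_i|\le1/\delta\}}\,m(\xi_i)^{-1/2},
$$
and the kernels $T_\delta^\pm$ obtained by replacing $m$ with $m^\pm$. Each variable $x_e$ occurs in exactly two factors of $Z_\pi$. Hence
\begin{equation}\label{3.5}
Z_\pi(T_\delta)=\int_{K_\pi}\prod_{e=1}^{qn}\frac1{m(x_e)}\,dx,\qquad Z_\pi(T_\delta^\pm)=\int_{K_\pi}\prod_{e=1}^{qn}\frac1{m^\pm(x_e)}\,dx,
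\end{equation}
where $K_\pi\subset\R^{Nqn}$ is the compact, convex, symmetric set defined by the characteristic functions.

We write these weights as superpositions of characteristic functions. For $z=(\tau,t_0,\dots,t_k)\in\R^{k+2}$, the function
$$
\omega(z)=e^\tau\prod_{j=0}^k\exp\big(\tau+t_j-e^{\tau+t_j}\big)
$$
is log-concave. If $y_0>0$ and $y_1,\dots,y_k\ge0$, integrating first in the variables $t_j$ gives
\begin{equation}\label{3.6}
\int_{\R^{k+2}}\omega(z)\prod_{j=0}^k\chi_{\{y_j\le e^{t_j}\}}\,dz=\int_\R e^\tau e^{-e^\tau(y_0+\dots+y_k)}\,d\tau=\frac1{y_0+\dots+y_k}.
\end{equation}
For $\mathbf z=(z_1,\dots,z_{qn})$ with $z_e=(\tau_e,t_{e,0},\dots,t_{e,k})$, let $\Omega(\mathbf z)=\prod_e\omega(z_e)$ and
$$
C(\mathbf z)=\{x\in K_\pi:\ m_j(x_e)\le e^{t_{e,j}}\ \ \text{for all }e\text{ and }j\}.
$$
This set is convex and symmetric. We define $C^\pm(\mathbf z)$ in the same way, with $m_0^\pm$ in place of $m_0$. These two sets are compact and symmetric, but they need not be convex. By \eqref{3.6},
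\begin{equation}\label{3.7}
\chi_{K_\pi}(x)\prod_e\frac1{m(x_e)}=\int\Omega(\mathbf z)\chi_{C(\mathbf z)}(x)\,d\mathbf z,
\end{equation}
and the same formula holds for $m^\pm$ and $C^\pm$.

\begin{lemma}\label{lm 3.1}
Under the hypotheses of Proposition \ref{pr 3.1}, for all $\delta$, $n$ and $\pi$ we have
$$
Z_\pi(T_\delta)^2\ge Z_\pi(T_\delta^+)Z_\pi(T_\delta^-).
$$
\end{lemma}

\begin{proof}
The function $\Omega$ is log-concave. So, by \eqref{3.5}, \eqref{3.7} and the Pr\'ekopa--Leindler inequality, it suffices to prove that
\begin{equation}\label{3.8}
|C(\mathbf z)|^2\ge|C^+(\mathbf z^+)|\,|C^-(\mathbf z^-)|\quad{\rm if}\quad\mathbf z=\frac{\mathbf z^++\mathbf z^-}2.
\end{equation}
We may assume that the right hand side is positive. Let $K^\pm$ be the convex hull of $C^\pm(\mathbf z^\pm)$, and let $W$ be given by \eqref{3.2}. In view of \eqref{3.3}, we only have to check that $W\subset C(\mathbf z)$.

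Let $x\in W$. Since $h_{K^\pm}\le h_{K_\pi}$, we have $x\in K_\pi$. Fix $e$ and $j$. By the Hahn--Banach theorem, there is $\theta\in\Theta_j$ with $\theta\cdot x_e=\norm{x_e}_j$. Let $y\in(\R^N)^{qn}$ have the entry $\theta$ in the place $e$ and zero elsewhere. Then $h_{K^\pm}(y)=|\theta\cdot\xi^\pm|$, where $\xi^\pm$ is the $e$-th entry of some point of $C^\pm(\mathbf z^\pm)$. The definition of $W$ gives
$$
\norm{x_e}_j^{2s_j}\le|\theta\cdot\xi^+|^{s_j}|\theta\cdot\xi^-|^{s_j}.
$$
If $j\ge1$, it follows that $m_j(x_e)^2\le m_j(\xi^+)m_j(\xi^-)$. If $j=0$, it follows from \eqref{3.1} that $m_0(x_e)^2\le m_0^+(\xi^+)m_0^-(\xi^-)$. In both cases,
$$
m_j(x_e)^2\le e^{t^+_{e,j}+t^-_{e,j}}=e^{2t_{e,j}}.
$$
Thus $x\in C(\mathbf z)$, and \eqref{3.8} is proved.
\end{proof}

We now remove the parameter $\delta$. The supremum in $\Lambda$ runs over even functions only, while the one in $\norm{T_\delta}$ does not. The first step of the next proof deals with this difference.

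\begin{lemma}\label{lm 3.2}
We have
$$
\limsup_{\delta\to0^+}\frac{\norm{T_\delta}}{|B_\delta|}\le\Lambda(m)\quad{\rm and}\quad\liminf_{\delta\to0^+}\frac{\norm{T_\delta^\pm}}{|B_\delta|}\ge\Lambda(m^\pm).
$$
\end{lemma}

\begin{proof}
Fix $\delta>0$ and $a>0$. Let $\psi$ be a bounded odd function on $\R^N$ with Lipschitz constant at most $1$, and consider for $\varepsilon\in\R$ the kernels
$$
T^{a,\varepsilon}(\xi_1,\dots,\xi_q)=T_\delta(\xi_1,\dots,\xi_q)\prod_{i=1}^qe^{\frac12(\varepsilon\psi(\xi_i)-a|\xi_i|^2)}.
$$
With $\Psi(x)=\sum_e\psi(x_e)$, formula \eqref{3.7} gives
$$
Z_\pi(T^{a,\varepsilon})=\int\Omega(\mathbf z)G_{\mathbf z}(\varepsilon)\,d\mathbf z,\qquad G_{\mathbf z}(\varepsilon)=\int_{C(\mathbf z)}e^{\varepsilon\Psi(x)-a|x|^2}\,dx.
$$
Since $\frac{|\varepsilon|}2t-\frac a4t^2\le\frac{\varepsilon^2}{4a}$ for $t=|x_e-y_e|$, we have
$$
\frac\varepsilon2\big(\Psi(x)-\Psi(y)\big)-\frac a2\big(|x|^2+|y|^2\big)\le\frac{qn\varepsilon^2}{4a}-a\Big|\frac{x+y}2\Big|^2.
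$$
The set $C(\mathbf z)$ is symmetric, so $G_{\mathbf z}(\varepsilon)=G_{\mathbf z}(-\varepsilon)$. It is also convex, so the Pr\'ekopa--Leindler inequality yields $G_{\mathbf z}(\varepsilon)\le e^{qn\varepsilon^2/(4a)}G_{\mathbf z}(0)$. By \eqref{3.4},
\begin{equation}\label{3.9}
\norm{T^{a,\varepsilon}}\le e^{\frac{q\varepsilon^2}{8a}}\norm{T^{a,0}}.
\end{equation}

The kernel $T^{a,0}$ is square integrable, so its form is weakly continuous on bounded sets of $L^2$, and $\norm{T^{a,0}}$ is attained at some $f\ge0$ with $\norm{f}_{L^2}=1$. Testing $T^{a,\varepsilon}$ with $fe^{-\varepsilon\psi/2}$ and using \eqref{3.9}, we obtain
$$
1\le e^{\frac{q\varepsilon^2}{8a}}\Big(\int_{\R^N}f^2e^{-\varepsilon\psi}\,d\xi\Big)^{q/2},\qquad\forall\,\varepsilon\in\R.
$$
Hence $\int\psi f^2\,d\xi=0$. As $f$ does not depend on $\psi$, we conclude that $f$ is even.

Let $\tau_\eta f=f(\cdot+\eta)$. We have $\norm{T^{a,0}}\le\int_{B_\delta}(wf)^{*q}(\eta)\,d\eta$ and
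$$
(wf)^{*q}(\eta)=\big[(w\,\tau_\eta f)*(wf)^{*p}\big](0)+\big[((\tau_\eta w-w)\tau_\eta f)*(wf)^{*p}\big](0).
$$
Since $w$ and $f$ are even, in the first term we may replace $\tau_\eta f$ by its even part. This term is then at most $\Lambda(m)$, by Banach's theorem \eqref{5.1} in the space of even $L^2$ functions. We estimate the second term by \eqref{2.1}. Letting $a\to0^+$, we arrive at
$$
\frac{\norm{T_\delta}}{|B_\delta|}\le\Lambda(m)+\norm{w}_{L^r}^p\sup_{|\eta|\le\delta}\norm{\tau_\eta w-w}_{L^r},
$$
which implies the first assertion.

For the second one, let $f\ge0$ be even and compactly supported with $\norm{f}_{L^2}=1$, and let $g=(m^\pm)^{-1/2}f$. For small $\delta$ we have $\norm{T_\delta^\pm}\ge\int_{B_\delta}g^{*q}\,d\eta$. As $g^{*q}$ is continuous, the lower limit is at least $g^{*q}(0)$. By \eqref{2.1} and density, the supremum of these values is $\Lambda(m^\pm)$.
\end{proof}

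\noindent{\bf Proof of Proposition \ref{pr 3.1}.} Lemma \ref{lm 3.1} and Proposition \ref{pr 5.2} give $\norm{T_\delta}^2\ge\norm{T_\delta^+}\,\norm{T_\delta^-}$. By Lemma \ref{lm 3.2}, we get $\Lambda(m)^2\ge\Lambda(m^+)\Lambda(m^-)$, and we conclude by \eqref{2.3}. \hfill$\Box$

\section{Uniqueness and nondegeneracy}

In this section, we apply Proposition \ref{pr 3.1} to perturbations of $m_0$ and prove the main theorems. For $\xi,\eta\in\R^N$ and $\theta\in\Theta_0$, let
$$
\cD(\xi,\eta,\theta)=\log\frac{m_0(\xi)\,m_0(\eta)}{\big(\lambda+|\theta\cdot\xi|^{s_0}|\theta\cdot\eta|^{s_0}\big)^2}.
$$
This quantity measures the room left in \eqref{3.1} when $m_0^\pm=m_0$.

\begin{lemma}\label{lm 4.1}
Let $\psi$ be an even Lipschitz function with compact support in $\cO$. Then there is $c_1>0$ such that
$$
|\psi(\xi)-\psi(\eta)|^2\le c_1\cD(\xi,\eta,\theta),\qquad\forall\,\xi,\eta\in\R^N,\ \ \theta\in\Theta_0.
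$$
\end{lemma}

\begin{proof}
Put $s=s_0$, $X=\norm{\xi}_0^s$ and $Y=\norm{\eta}_0^s$. Then $\cD=\cD_1+\cD_2$, where
$$
\cD_1=\log\Big(1+\frac{\lambda(X-Y)^2}{(\lambda+XY)^2}\Big)\ge0,\qquad\cD_2=2\log\frac{\lambda+XY}{\lambda+|\theta\cdot\xi|^s|\theta\cdot\eta|^s}\ge0.
$$
There is nothing to prove if $\psi(\xi)=\psi(\eta)=0$, so by symmetry we assume that $\xi\in{\rm supp}\,\psi$. Since $\psi$ is even, we may also assume that $\theta\cdot\xi\ge0$ and $\theta\cdot\eta\ge0$. Now $X$ stays in a compact subset of $(0,+\infty)$. The constants below are positive and independent of $\xi$, $\eta$ and $\theta$.

In the case $Y\notin[\frac X2,2X]$, we have $\cD_1\ge c_2$, and the estimate holds because $\psi$ is bounded.

In the case $Y\in[\frac X2,2X]$, also $Y$ stays in a compact subset of $(0,+\infty)$, and so
\begin{equation}\label{4.1}
\cD_1\ge c_3\big(\norm{\xi}_0-\norm{\eta}_0\big)^2.
\end{equation}
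Let $\xi'=\xi/\norm{\xi}_0$, $\eta'=\eta/\norm{\eta}_0$ and $b=\norm{\frac12(\xi'+\eta')}_0\le1$. We have
$$
\sqrt{(\theta\cdot\xi')(\theta\cdot\eta')}\le\frac12\,\theta\cdot(\xi'+\eta')\le b,
$$
and therefore
\begin{equation}\label{4.2}
\cD_2\ge2\log\frac{\lambda+XY}{\lambda+XYb^{2s}}\ge\frac{2XY(1-b^{2s})}{\lambda+XY}\ge c_4(1-b^2).
\end{equation}
The function $\gamma(t)=\norm{\xi'+t(\eta'-\xi')}_0^2$ is convex. Since $\xi'$ stays in a compact subset of $\cO$ and $\eta'$ is bounded, we have $\gamma''\ge c_5|\xi'-\eta'|^2$ on a fixed interval $[0,t_0]$ with $0<t_0\le\frac12$. Regarding $\gamma''$ as a nonnegative measure, we find
\begin{equation}\label{4.3}
\begin{split}
1-b^2&=\frac{\gamma(0)+\gamma(1)}2-\gamma\Big(\frac12\Big)\\
&=\frac12\int_0^1\min\{t,1-t\}\,\gamma''(dt)\ge c_6|\xi'-\eta'|^2.
\end{split}
\end{equation}
By \eqref{4.1}, \eqref{4.2} and \eqref{4.3}, we get $\cD\ge c_7|\xi-\eta|^2$. The estimate follows since $\psi$ is Lipschitz.
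\end{proof}

The next estimate yields both the uniqueness and the even part of the nondegeneracy.

\begin{proposition}\label{pr 4.1}
For every even $\varphi\in C_c^\infty(\cO)$ there is $c_8>0$ with the following property. If $u,v\in H$ satisfy $\int u^q\,dx=\int v^q\,dx=1$ and
$$
\kappa:=\norm{u}_m^2+\norm{v}_m^2-2S(m)\le1,
$$
then
$$
\Big|\int_{\R^N}\varphi\,\big(|\hat u|^2-|\hat v|^2\big)\,d\xi\Big|\le c_8\sqrt\kappa.
$$
\end{proposition}

\begin{proof}
We apply Lemma \ref{lm 4.1} to $\psi=\varphi/m_0$ and define, for $|\varepsilon|\le1$,
$$
m_0^\pm=m_0\exp\Big(\pm\varepsilon\psi+\frac{c_1}8\varepsilon^2\Big).
$$
These functions satisfy \eqref{3.1}, because
$$
\cD+\varepsilon\big(\psi(\xi)-\psi(\eta)\big)+\frac{c_1}4\varepsilon^2\ge\Big(\sqrt\cD-\frac{\sqrt{c_1}}2|\varepsilon|\Big)^2\ge0.
$$
Moreover, $m^\pm\le(1+c_9\varepsilon^2)m\pm\varepsilon\varphi$ with $c_9$ independent of $\varepsilon$. Proposition \ref{pr 3.1} gives
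\begin{align*}
2S(m)&\le S(m^+)+S(m^-)\le\norm{u}_{m^+}^2+\norm{v}_{m^-}^2\\
&\le(1+c_9\varepsilon^2)\big(2S(m)+\kappa\big)+\varepsilon\int_{\R^N}\varphi\,\big(|\hat u|^2-|\hat v|^2\big)\,d\xi.
\end{align*}
Both signs of $\varepsilon$ are allowed. Hence
$$
\Big|\int_{\R^N}\varphi\,\big(|\hat u|^2-|\hat v|^2\big)\,d\xi\Big|\le\frac\kappa\varepsilon+c_9\big(2S(m)+1\big)\varepsilon,\qquad\forall\,\varepsilon\in(0,1].
$$
We take $\varepsilon=\sqrt\kappa$ if $\kappa>0$, and we let $\varepsilon\to0^+$ if $\kappa=0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{teo 1}.} We begin with $(i)$. Let $u$ and $v$ be two minimizers of \eqref{S}. By Proposition \ref{pr 4.1} with $\kappa=0$, the even continuous function $|\hat u|^2-|\hat v|^2$ vanishes in $\cO$, and then everywhere by \eqref{b}. So all ground states have the same $|\hat u|$, and $(i)$ follows from Lemmas \ref{lm 2.1} and \ref{lm 2.2}.

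If an orthogonal map $R$ preserves $A$, then $Q\circ R$ is a ground state with positive Fourier transform. This gives $(ii)$.

It remains to prove $(iii)$. Let $q$ be even and $u=u_1+iu_2\ne0$ with $u_1,u_2\in H$. Then
$$
\norm{u}_{L^q}^2=\norm{u_1^2+u_2^2}_{L^{q/2}}\le\norm{u_1}_{L^q}^2+\norm{u_2}_{L^q}^2\le S(m)^{-1}\norm{u}_m^2.
$$
Equality holds for $u=\alpha Q(\cdot-x_0)$. Conversely, if equality holds, then $u_l=\alpha_lQ(\cdot-x_l)$ with $\alpha_l\in\R$ for $l=1,2$, by $(i)$. If $\alpha_1\alpha_2\ne0$, equality in Minkowski's inequality shows that $Q^2(\cdot-x_1)$ and $Q^2(\cdot-x_2)$ are proportional, and hence equal. Since $Q^2$ is integrable, $x_1=x_2$. \hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{teo 2}.} We first show that $\partial_jQ\in\ker L$. The function $v_h=Q(\cdot+h)-Q$ satisfies
$$
m(D)v_h=V_hv_h,\qquad V_h=\sum_{l=0}^{p-1}Q(\cdot+h)^lQ^{p-1-l}.
$$
We have $|V_h|\le p\,(|Q|^{p-1}+|Q(\cdot+h)|^{p-1})$, and $|Q|^{p-1}$ is the sum of a bounded function and a function with arbitrarily small norm in $L^{q/(q-2)}$. Testing with $v_h$ and using the embedding $H\subset L^q$, we obtain $\norm{v_h}_m^2\le c_{10}\norm{v_h}_{L^2}^2$. Choose $R$ such that $m\ge2c_{10}$ outside $B_R$. Then
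$$
\norm{v_h}_m^2\le2c_{10}\int_{B_R}|\hat v_h|^2\,d\xi\le c_{11}|h|^2.
$$
So the difference quotients of $Q$ converge weakly in $H$ to $\partial_jQ$. Since $V_h\to pQ^{p-1}$ in $L^{q/(q-2)}$, we get $L\partial_jQ=0$.

Conversely, let $v\in\ker L$ and $g=\hat Q>0$. As $Q$ is even, the even and the odd part of $v$ belong to $\ker L$, and we treat them separately.

\smallskip

Case $(a)$: $v$ is even. Then $\hat v$ is real, even and continuous. Let $a=\norm{Q}_m^2=\int Q^q\,dx$. From $LQ=(1-p)Q^p$ and $Lv=0$, we deduce that $\int Q^pv\,dx=0$, that $Q$ and $v$ are orthogonal in $H$, and that $p\int Q^{p-1}v^2\,dx=\norm{v}_m^2$. Therefore, as $t\to0$,
\begin{align*}
\norm{Q+tv}_m^2&=a+t^2\norm{v}_m^2,\\
\int_{\R^N}(Q+tv)^q\,dx&=a+\frac q2t^2\norm{v}_m^2+O(|t|^3).
\end{align*}
Let $u_t$ be the positive multiple of $Q+tv$ with $\int u_t^q\,dx=1$. The terms of order $t^2$ cancel, so that $\norm{u_t}_m^2=S(m)+O(|t|^3)$. For even $\varphi\in C_c^\infty(\cO)$, Proposition \ref{pr 4.1} yields
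$$
2t\,a^{-2/q}\int_{\R^N}\varphi g\hat v\,d\xi+O(t^2)=\int_{\R^N}\varphi\,\big(|\hat u_t|^2-|\hat u_0|^2\big)\,d\xi=O(|t|^{3/2}).
$$
Hence $\int\varphi g\hat v\,d\xi=0$. It follows that $\hat v=0$ in $\cO$, and $v=0$ by \eqref{b}.

\smallskip

Case $(b)$: $v$ is odd. Then $\hat v=i\phi g$, where $\phi$ is real, odd and continuous. On the subspace $\xi_1+\dots+\xi_q=0$, we consider the measure
$$
d\nu=c_0\,g(\xi_1)\cdots g(\xi_q)\,d\xi_1\cdots d\xi_{q-1}.
$$
It is invariant under permutations of the $\xi_l$, and by \eqref{2.5} each of its marginals is $mg^2\,d\xi$. Using \eqref{2.2}, we find
$$
\norm{v}_m^2=\int\phi(\xi_1)^2\,d\nu,\qquad\int_{\R^N}Q^{p-1}v^2\,dx=-\int\phi(\xi_1)\phi(\xi_2)\,d\nu.
$$
Consequently,
$$
0=\langle Lv,v\rangle=\frac1q\int\big(\phi(\xi_1)+\dots+\phi(\xi_q)\big)^2\,d\nu.
$$
By continuity, the sum vanishes on the whole subspace. Choosing the points $\xi,\eta,-\xi-\eta,0,\dots,0$, we see that $\phi$ is additive, and hence linear. Thus $v$ is a linear combination of the $\partial_jQ$. \hfill$\Box$

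\medskip

\noindent{\bf Proof of Theorem \ref{teo 3}.} Let $m=1+|\xi|^{2s}$. For $u\ne0$ and $\mu>0$, the function $u_\mu=\mu^{N/q}u(\mu\,\cdot)$ has the same $L^q$ norm as $u$, and
$$
\norm{u_\mu}_m^2=\mu^{2s(1-\vartheta)}\norm{(-\Delta)^{s/2}u}_{L^2}^2+\mu^{-2s\vartheta}\norm{u}_{L^2}^2.
$$
Since $0<\vartheta<1$, the minimum over $\mu$ is attained, and it is a fixed multiple of $\norm{(-\Delta)^{s/2}u}_{L^2}^{2\vartheta}\norm{u}_{L^2}^{2(1-\vartheta)}$. So $u$ is an optimizer of \eqref{1.2} if and only if some $u_\mu$ minimizes $\norm{\cdot}_m/\norm{\cdot}_{L^q}$. We conclude by $(iii)$ of Theorem \ref{teo 1}. \hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{teo 4}.} Let $\lambda_+,\lambda_->0$ and $\lambda=\sqrt{\lambda_+\lambda_-}$. By the Cauchy--Schwarz inequality, the functions $m_0^\pm=\lambda_\pm+\norm{\cdot}_0^{2s_0}$ satisfy \eqref{3.1}. Hence Proposition \ref{pr 3.1} and \eqref{d} give
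\begin{equation}\label{4.4}
d\big(\sqrt{\lambda_+\lambda_-}\big)^2\le d(\lambda_+)\,d(\lambda_-).
\end{equation}

Next, we compare energy and action as in \cite{DST}. Put $\ell(\mu)=I(M)+\frac12\mu M$. For $\mu>0$, let $Q_\mu$ be a ground state of $(P_\mu)$ and choose $t>0$ with $\norm{tQ_\mu}_{L^2}^2=M$. Then
\begin{equation}\label{4.5}
\ell(\mu)\le J_\mu(tQ_\mu)\le J_\mu(Q_\mu)=d(\mu).
\end{equation}
A minimizer $u$ of \eqref{I} satisfies $A(D)u+\mu u=u^p$ for some $\mu\in\R$. Since $I(M)<0$, we have $\int u^q\,dx>0$ and
$$
\mu M=-2I(M)+\Big(1-\frac2q\Big)\int_{\R^N}u^q\,dx>0.
$$
Thus $d(\mu)\le J_\mu(u)=\ell(\mu)$. By \eqref{4.5}, $u$ is a ground state of $(P_\mu)$ and $d(\mu)=\ell(\mu)$.

Suppose that two minimizers have multipliers $\lambda_+\ne\lambda_-$, and let $\lambda=\sqrt{\lambda_+\lambda_-}$. The affine function $\ell$ is positive at $\lambda_\pm$, hence at $\lambda$. Using \eqref{4.5}, we obtain
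$$
d(\lambda_+)d(\lambda_-)=\ell(\lambda)^2+\frac12MI(M)(\lambda_++\lambda_--2\lambda)<\ell(\lambda)^2\le d(\lambda)^2,
$$
which contradicts \eqref{4.4}. So all minimizers are ground states of the same problem, and Theorem \ref{teo 1} applies. \hfill$\Box$

\begin{remark}
{\rm For even $N$, Theorem \ref{teo 3} does not depend on \cite{O}. Indeed, the modulus of the Fourier transform of a ground state is radial by \cite{LS}, so Proposition \ref{pr 4.1} is needed only for radial $\varphi$. If we identify $\R^N$ with $\C^{N/2}$, the bodies $K^\pm$ in Lemma \ref{lm 3.1} are then unit balls of complex norms, and for such bodies \eqref{3.3} was proved in \cite{R}.}
\end{remark}

\section{Appendix: Norms of kernels}

We use the notions of kernel, $\norm{T}$ and $Z_\pi(T)$ introduced in Section 3. We need the theorem of Banach \cite{B}: every bounded symmetric $q$-linear form $\Phi$ on a real Hilbert space satisfies
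\begin{equation}\label{5.1}
|\Phi(f_1,\dots,f_q)|\le\Big(\sup_{\norm{f}=1}|\Phi(f,\dots,f)|\Big)\prod_{i=1}^q\norm{f_i}.
\end{equation}
For the forms in this paper, the supremum may be restricted to $f\ge0$, since $|\Phi(f,\dots,f)|\le\Phi(|f|,\dots,|f|)$.

If $T$ and $T'$ are kernels on $(\R^D)^q$ and $(\R^{D'})^q$, we define a kernel on $(\R^{D+D'})^q$ by
$$
(T\boxtimes T')\big((\xi_1,\eta_1),\dots,(\xi_q,\eta_q)\big)=T(\xi_1,\dots,\xi_q)\,T'(\eta_1,\dots,\eta_q).
$$
The multiplicativity of the norm in $(i)$ below is known for tensors with nonnegative entries, see \cite{ZCH}.

\begin{proposition}\label{pr 5.1}
Let $T$ and $T'$ be kernels. Then,

$(i)$ $Z_\pi(T\boxtimes T')=Z_\pi(T)Z_\pi(T')$ and $\norm{T\boxtimes T'}=\norm{T}\,\norm{T'}$;

$(ii)$ $\big(\E Z_\pi(T)\big)^{\frac1{2n}}\to\norm{T}$ as $n\to\infty$.
\end{proposition}

\begin{proof}
The first identity in $(i)$ follows from Fubini's theorem, and product test functions give $\norm{T\boxtimes T'}\ge\norm{T}\,\norm{T'}$. Conversely, let $F\ge0$ be a unit vector of $L^2(\R^{D+D'})$. Then $f(\xi)=\norm{F(\xi,\cdot)}_{L^2}$ is a unit vector of $L^2(\R^D)$. Integrating first in $\eta$ and using \eqref{5.1}, we get
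$$
\iint T(\xi)T'(\eta)\prod_{i=1}^qF(\xi_i,\eta_i)\,d\eta\,d\xi\le\norm{T'}\int T(\xi)\prod_{i=1}^qf(\xi_i)\,d\xi\le\norm{T'}\,\norm{T}.
$$

We turn to $(ii)$. The average $\Pi$ of all permutations of the $qn$ variables is the orthogonal projection of $L^2((\R^D)^{qn})$ onto the symmetric functions. Hence
$$
\E Z_\pi(T)=\langle T^{\otimes n},\Pi T^{\otimes n}\rangle=\norm{\Pi T^{\otimes n}}_{L^2}^2.
$$
If $\norm{f}_{L^2}=1$, then $f^{\otimes qn}$ is a symmetric unit vector, and its scalar product with $T^{\otimes n}$ is $\langle T,f^{\otimes q}\rangle^n$. So $\E Z_\pi(T)\ge\norm{T}^{2n}$.

For the upper bound, we first assume that $T\in V^{\otimes q}$, where $V$ is the complex span of the characteristic functions of $b$ disjoint cubes in $\R^D$. Let $\sigma$ be the invariant probability measure on the unit sphere of $V$. The symmetric subspace of $V^{\otimes qn}$ is an irreducible representation of the unitary group of $V$, of dimension $\binom{qn+b-1}{b-1}\le(qn+1)^b$. By Schur's lemma, see for instance \cite{H},
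$$
\norm{\Pi F}_{L^2}^2=\binom{qn+b-1}{b-1}\int|\langle F,f^{\otimes qn}\rangle|^2\,d\sigma(f),\qquad\forall\,F\in V^{\otimes qn}.
$$
Since $T\ge0$, we have $|\langle T,f^{\otimes q}\rangle|\le\langle T,|f|^{\otimes q}\rangle\le\norm{T}$ on the unit sphere. Taking $F=T^{\otimes n}$, we obtain
$$
\E Z_\pi(T)\le(qn+1)^b\norm{T}^{2n}.
$$

For a general kernel $T$, we divide $\R^D$ into cubes of side $h$. Let $T_h$ be equal, on each product of $q$ such cubes, to the supremum of $T$ on that product. Then $T_h$ is a kernel of the type just considered, and $T_h\ge T$. Therefore
$$
\limsup_{n\to\infty}\big(\E Z_\pi(T)\big)^{\frac1{2n}}\le\norm{T_h}\le\norm{T}+\norm{T_h-T}_{L^2}.
$$
The last term tends to zero with $h$, because $T$ is bounded, compactly supported and continuous almost everywhere.
\end{proof}

\begin{proposition}\label{pr 5.2}
Let $T$, $T^+$ and $T^-$ be kernels such that $Z_\pi(T)^2\ge Z_\pi(T^+)Z_\pi(T^-)$ for all $n$ and $\pi$. Then
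$$
\norm{T}^2\ge\norm{T^+}\,\norm{T^-}.
$$
\end{proposition}

\begin{proof}
We may assume that $\rho=\norm{T^+}\,\norm{T^-}$ is positive. Let $U=T^+\boxtimes T^-$ and $Y_\pi=Z_\pi(T^+)Z_\pi(T^-)$. By Proposition \ref{pr 5.1}, we have $Y_\pi=Z_\pi(U)$, $Y_\pi^2=Z_\pi(U\boxtimes U)$ and
$$
(\E Y_\pi)^{\frac1{2n}}\to\rho,\qquad(\E Y_\pi^2)^{\frac1{2n}}\to\rho^2.
$$
H\"older's inequality gives $\E Y_\pi\le(\E\sqrt{Y_\pi})^{2/3}(\E Y_\pi^2)^{1/3}$. Hence
$$
\E Z_\pi(T)\ge\E\sqrt{Y_\pi}\ge(\E Y_\pi)^{3/2}(\E Y_\pi^2)^{-1/2}.
$$
Taking the power $\frac1{2n}$ and letting $n\to\infty$, we conclude that $\norm{T}\ge\rho^{1/2}$.
\end{proof}

\end{document}
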